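\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[hmarginratio={1:1},scale=0.8]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Div}{div}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{S^{n-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}

\title[Uniqueness of small crystals]{Uniqueness and sharp stability for small crystals in a convex potential with arbitrary surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equilibrium shape of a crystal in a convex potential is studied, with no smoothness, ellipticity, or symmetry imposed on the surface tension. In every dimension, minimizers of small mass are shown to be unique up to translation. This is derived from a stability inequality whose exponent is optimal and whose constant depends only on the dimension.
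\end{abstract}

\maketitle

\section{Introduction}

Among all sets of a given volume, an anisotropic surface energy is minimized by a single convex set and its translates. This is \emph{Wulff's theorem}, the basic fact about the equilibrium shape of crystals. For convex sets it is Minkowski's first inequality together with its equality case. The sharp quantitative form of the theorem is due to Figalli-Maggi-Pratelli \cite{FMP}: the excess of energy controls the square of the distance to the nearest minimizer, whatever the surface tension may be.

Once the crystal is placed in an external field, the minimizer is no longer explicit, and even its uniqueness becomes unclear. The purpose of this paper is to show that for a \emph{convex} potential and a \emph{small} crystal, both the uniqueness and its sharp quantitative form survive, for every surface tension and in every dimension.

Let $n\geq 2$, let $W\subset\rn$ be a convex body containing the origin in its interior, and let $f=h_W$ be its support function. One calls $f$ the \emph{surface tension} and $W$ the \emph{Wulff shape}. A potential $g:\rn\to\mathbb R$ is \emph{coercive} if $g(x)\to\infty$ as $|x|\to\infty$. The surface energy and the free energy of a set $E$ of finite volume and finite perimeter are
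\[
P(E)=\int_{\partial^*E}f(\nu_E)\,d\Hn,\qquad \E(E)=P(E)+\int_E g\,dx .
\]
A \emph{minimizer of mass $m$} is a set that minimizes $\E$ under the constraint $|E|=m$. Sets that differ by a null set are identified, and we write
\[
\alpha(E,F)=\inf_{y\in\rn}|E\triangle(F+y)| .
\]

A question going back to Almgren asks whether minimizers are convex when $g$ is convex; see \cite{FM,McCann}. McCann \cite[p.~700]{McCann} raised the question of uniqueness along with it. We consider the small mass case.

\begin{problem}[The uniqueness problem for small crystals]\label{problem}
Let $W$ be arbitrary and let $g$ be convex and coercive. Is the minimizer of mass $m$ unique up to translation for all sufficiently small $m$? If so, how does the excess of free energy control the distance to the minimizer?
\end{problem}

In the plane, McCann \cite{McCann} showed that each component of a minimizer is convex and is the only optimal convex shape of its mass. De Philippis-Goldman \cite{DG} proved connectedness for smooth elliptic tensions, which in the plane gives uniqueness for such tensions. See also Indrei-Karakhanyan \cite{IK2,IK3} for results in dimensions two and three. For large masses, convexity and uniqueness follow from the study of a problem without volume constraint; see Caselles-Chambolle \cite{CC} and the recent \cite{large}.

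The small mass regime was studied by Figalli-Maggi \cite{FM}. They proved that rescaled minimizers are uniformly close to $W$, and that they are convex if $n=2$, or if the data are smooth and $f$ is uniformly elliptic. When $W$ is a polytope, Figalli-Zhang \cite{FZ} showed that small minimizers are convex polytopes with the same facet normals. For locally bounded potentials, Indrei \cite{Indrei} proved that, given $\eps>0$, every set of nearly minimal energy is within relative distance $\eps$ of a translate of a minimizer once $m<m_0(\eps)$. In the arXiv version of \cite{Indrei}, uniqueness up to translation is stated as a consequence. However, the threshold $m_0$ depends on $\eps$, and uniqueness up to translation is in fact false in that generality; see Proposition \ref{prop example}.

Our main result is a complete solution to Problem \ref{problem}.

\begin{theorem}\label{thm main}
There exists $c_n>0$, depending only on $n$, with the following property. For every Wulff shape $W\subset\rn$ and every convex coercive $g:\rn\to\mathbb R$, there exists $m_0>0$ such that, for each $m\in(0,m_0]$, there is a convex body $K_m$ of volume $m$ with
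\begin{equation}\label{eq main}
\E(F)-\E(K_m)\geq c_n|W|^{\frac1n}m^{\frac{n-1}{n}}\left(\frac{\alpha(F,K_m)}{m}\right)^2
\end{equation}
for every set $F$ of finite perimeter and volume $m$. In particular, $K_m$ is a minimizer of mass $m$, and every minimizer of mass $m$ is a translate of $K_m$.
\end{theorem}

If $g$ is strictly convex, then so is $y\mapsto\int_{K_m+y}g$, and there is exactly one minimizer. The exponent $2$ in \eqref{eq main} cannot be lowered, as is seen by taking for $W$ a ball, for $g$ a nonnegative function vanishing near the origin, and for $F$ nearly round ellipsoids. We make no claim about masses larger than $m_0$. In particular, Almgren's question for intermediate masses is not settled here.

The smallness that is needed does not deteriorate as the surface tension degenerates. By John's theorem, we may normalize $W$ so that $B\subset W\subset nB$, where $B$ is the unit ball. Theorem \ref{thm main} is obtained by rescaling the following statement.

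\begin{theorem}\label{thm uniform}
There exist $\eps_n,c_n'>0$, depending only on $n$, with the following property. If $B\subset W\subset nB$ and $g$ is convex, coercive, and $\eps_n$-Lipschitz, then there is a convex body $K$, contained in a translate of $2W$, such that $|K|=|W|$ and
\[
\E(F)-\E(K)\geq c_n'\,\alpha(F,K)^2\qquad\text{whenever }|F|=|W| .
\]
\end{theorem}

Let us explain where the difficulty lies. By \cite{FMP}, two minimizers are close to $W$, and hence to each other. To show that they coincide, one needs strict convexity of the energy near $W$. For a general $W$ there is no regularity theory that would make the relative curvatures of a minimizer uniformly close to those of $W$, so the second variation may degenerate on a set about which we know only that its area is small. Moreover, $g$ may be flat or non-differentiable near its minimum, so translations may cost almost nothing and still interact with changes of shape.

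The proof has three ingredients. The first is a spectral gap for the second variation that is uniform in $W$ (Proposition \ref{prop gap}). It is proved by converting a function in the approximate kernel into a family of convex bodies at a \emph{finite} distance from the crystal, to which \cite{FMP} applies. The second is a trace inequality for convex potentials, which controls translations (Lemma \ref{lemma trace}). The third is a barrier, obtained by solving a Minkowski problem, which shows that a perturbed minimizer differs from its convex hull by no more than a constant times the size of the perturbation (Proposition \ref{prop hull}).

Several ideas are borrowed. The convex hull is used as a subsolution as in Alvarez-Lasry-Lions \cite{ALL} and De Philippis-Goldman \cite{DG}, and the area of its contact set is bounded from below as in Almgren \cite{Almgren}. Auxiliary Monge-Amp\`ere equations and envelopes play comparable roles in the uniform estimates of Ko\l odziej \cite{Kol} and Guedj-Lu \cite{GL}. The passage from perturbed minimizers to arbitrary sets is a form of the selection principle of Cicalese-Leonardi \cite{CL}.

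Section \ref{section prelim} collects notation and the known results that we use. In Section \ref{section second}, we study the second variation and compare the energies of two convex bodies. Section \ref{section hull} deals with perturbed minimizers and their convex hulls. Theorems \ref{thm main} and \ref{thm uniform} are proved in Section \ref{section proof}.

\section{Convex bodies and the Wulff inequality}\label{section prelim}

Throughout the paper, $q=n-1$. The letters $c$ and $C$ denote positive constants that depend only on $n$ and may change from line to line. The same holds for constants implicit in $O(\cdot)$. General references are Schneider \cite{Schneider} for convex bodies and Maggi \cite{Maggi} for sets of finite perimeter.

A function $\psi$ on $\sn$ is extended to $\rn\setminus\{0\}$ by homogeneity of degree one. We write $D\psi$ for its gradient and $A_\psi(\nu)$ for the restriction of its Hessian to $\nu^\perp$. The linear functions $\ell_y(\nu)=y\cdot\nu$ satisfy $D\ell_y=y$ and $A_{\ell_y}=0$. A convex body $K$ is \emph{of class $C^\infty_+$} if $h_K$ is smooth and $A_K:=A_{h_K}$ is positive definite. Its surface area measure is then $dS_K=\det A_K\,d\sigma$, where $\sigma$ is the spherical Lebesgue measure, and $Dh_K(\nu)$ is the boundary point with outer normal $\nu$. In integrals against $S_K$, functions on $\rn$ are evaluated at $Dh_K(\nu)$. Recall that $\int\ell_y\,dS_K=0$ and $P(K)=\int f\,dS_K$. We write $d_H$ for the Hausdorff distance, and
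\[
g_y=y\cdot\nabla g,\qquad g_{yy}=D^2g(y,y).
\]

Suppose that $W$ and $K$ are of class $C^\infty_+$ and that $g$ is smooth and convex. Set
\[
X_\psi=A_K^{-1/2}A_\psi A_K^{-1/2},\qquad w=X_f,\qquad H_K=\tr w=\tr(A_fA_K^{-1}).
\]
Thus $H_K$ is the anisotropic mean curvature of $K$, and $dS_W=\det w\,dS_K$. Since $A\mapsto\tr(A_fA^{-1})$ is convex on positive definite matrices, the bodies $K_t=(1-t)K_0+tK_1$ satisfy
\begin{equation}\label{eq convex}
H_{K_t}\leq(1-t)H_{K_0}+tH_{K_1},\qquad g(Dh_{K_t})\leq(1-t)g(Dh_{K_0})+tg(Dh_{K_1}).
\end{equation}

For $\lambda\in\mathbb R$, let $s=\lambda-g(Dh_K)-H_K$. Regard $\E(K)-\lambda|K|$ as a function of $h_K$. Its derivative in the direction $\psi$ is $-\int s\psi\,dS_K$. The derivatives of $H_K$, $g(Dh_K)$, and $\log\det A_K$ in the direction $\phi$ are $-\tr(wX_\phi)$, $\nabla g\cdot D\phi$, and $\tr X_\phi$. Hence the second derivative is the symmetric form
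\begin{equation}\label{eq Q}
Q(\psi,\phi)=-\int\psi L\phi\,dS_K,\qquad L\phi=\tr\big((w+sI)X_\phi\big)-\nabla g\cdot D\phi .
\end{equation}
We abbreviate $Q(\psi)=Q(\psi,\psi)$. Since $L\ell_y=-g_y$, the divergence theorem gives
\begin{equation}\label{eq linear}
Q(\ell_y,\phi)=\int g_y\phi\,dS_K,\qquad Q(\ell_y)=\int_Kg_{yy}\,dx .
\end{equation}

The following is the quantitative Wulff inequality.

\begin{theorem}[\cite{FMP}]\label{thm FMP}
For every Wulff shape $W$ and every set $E$ of finite perimeter with $0<|E|=|rW|<\infty$,
\[
P(E)\geq n|W|^{\frac1n}|E|^{\frac{n-1}{n}}\left(1+c\,\frac{\alpha(E,rW)^2}{|E|^2}\right).
\]
\end{theorem}

We also use three classical facts about convex bodies.

\emph{Hilbert's theorem} (see \cite[Section 5]{KM}). If $K$ is of class $C^\infty_+$, then the self-adjoint operator $\psi\mapsto\tr X_\psi$ on $L^2(S_K)$ has exactly one positive eigenvalue, counted with multiplicity, and its kernel consists of the linear functions. The theorem is usually stated for the weight $h_K^{-1}S_K$, but neither assertion depends on the weight.

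\emph{Aleksandrov's variational formula} (see \cite[Section 7.5]{Schneider}). If $u$ and $\psi$ are continuous and $M_\tau=\{x:\ell_x\leq u+\tau\psi\text{ on }\sn\}$, then $\frac{d}{d\tau}|M_\tau|=\int\psi\,dS_{M_\tau}$ as long as $u+\tau\psi>0$.

\emph{The smooth Minkowski problem} (Cheng-Yau \cite{CY}, Pogorelov \cite{Pog}). Every smooth, positive, even function on $\sn$ equals $\det A_Z$ for an origin-symmetric body $Z$ of class $C^\infty_+$.

Finally, we need a regularity criterion.

\begin{lemma}[\cite{DG,DM}]\label{lemma regular}
Let $W$ be of class $C^\infty_+$, let $\partial E$ be the support of the perimeter measure of $E$, and let $x\in\partial E$. Assume that, for some $\Lambda\geq0$, we have $P(E)\leq P(F)+\Lambda|E\triangle F|$ whenever $E\triangle F$ lies in a small ball around $x$. If $x$ is on the boundary of an open ball that is contained in $E$ or disjoint from $E$, then $\partial E$ is a $C^1$ hypersurface with H\"older continuous normal near $x$.
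\end{lemma}

For an exterior ball this is \cite[Lemma 2.2]{DG}. The argument uses only the almost minimality: by the strong maximum principle \cite[Section 2]{DM}, every blow-up at $x$ is a half-space, and the $\eps$-regularity theorem applies. For an interior ball one passes to the complement of $E$ and the tension $f(-\nu)$.

\section{The second variation near the Wulff shape}\label{section second}

\begin{defi}\label{def admissible}
A quadruple $(W,g,K,\lambda)$ is $\eps$-admissible if $W$ and $K$ are of class $C^\infty_+$, $g$ is smooth and convex, and
\begin{enumerate}
\item for some $z\in\rn$, both $f$ and $h_{K-z}$ take values in $[\frac12,2n]$, and $|h_{K-z}-f|\leq\eps$;
\item $|\nabla g|\leq\eps$ on $\rn$, and $|\lambda-g-q|\leq\eps$ on $K$;
\item $s=\lambda-g(Dh_K)-H_K\geq0$.
\end{enumerate}
\end{defi}

In this section, $\eps$ is always smaller than a suitable constant depending only on $n$. When a single quadruple is considered, we translate $K$ and $g$ so that $z=0$, and we write $h=h_K$, $S=S_K$, and $\|\cdot\|$ for the norm of $L^2(S)$. By (1) and Cauchy's projection formula,
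\[
c\leq S(\sn)\leq C,\qquad c|y|\leq\|\ell_y\|\leq C|y| .
\]
By (3), the operator $L$ is elliptic. Note that no positive lower bound on $w+sI$ is assumed. We only have the following integral bounds.

\begin{lemma}\label{lemma w}
If $(W,g,K,\lambda)$ is $\eps$-admissible, then
\[
\int|w-I|^2\,dS\leq C\eps,\qquad\|Lh-q\|\leq C\sqrt\eps .
\]
\end{lemma}

\begin{proof}
By (2) and (3),
\begin{equation}\label{eq trace}
\tr w=q-s+O(\eps),\qquad 0\leq s\leq C(\eps+|w-I|).
\end{equation}
In particular, the eigenvalues of $w$ lie in $(0,n]$, where $\log t\leq t-1-c(t-1)^2$. Hence $\det w\leq1+C\eps-c|w-I|^2$. Multiply by $f$ and integrate against $S$. Since $\int f\det w\,dS=n|W|$ and $\int f\,dS=P(K)\leq n|W|+C\eps$, the first estimate follows. The second follows from the first and \eqref{eq trace}, because $Lh=q+(q-1)s+O(\eps)$.
\end{proof}

\subsection{A spectral gap}
The next lemma is the key to the paper. It says that the approximate kernel of $L$ consists of approximately linear functions, uniformly in $W$.

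\begin{lemma}\label{lemma kernel}
For every $\theta>0$, there exists $\eps=\eps(n,\theta)>0$ with the following property. If $(W,g,K,\lambda)$ is $\eps$-admissible and $\psi\in C^\infty(\sn)$ satisfies $|\psi|\leq1$ and $|L\psi|\leq\eps$, then $|\psi-\ell_y|\leq\theta$ for some $y\in\rn$.
\end{lemma}

\begin{proof}
Since $\int\psi Lh\,dS=\int hL\psi\,dS$, Lemma \ref{lemma w} gives
\begin{equation}\label{eq mean}
\left|\int\psi\,dS\right|\leq C\sqrt\eps .
\end{equation}
For $|\tau|\leq\frac14$, define
\[
u_\tau=h+2q(h-f)+\tau\psi,\qquad M_\tau=\{x\in\rn:\ell_x\leq u_\tau\text{ on }\sn\}.
\]
Then $\frac18B\subset M_\tau\subset CB$. Let $\Gamma_\tau$ be the compact set where $h_{M_\tau}=u_\tau$. If $x\in M_\tau$ and $x\cdot\nu=u_\tau(\nu)$, then $u_\tau-\ell_x$ attains its minimum $0$ at $\nu$, so that $x=Du_\tau(\nu)$ and $A_{u_\tau}(\nu)\geq0$. Every point of $\partial M_\tau$ arises in this way, and almost every such point has only one normal. By the area formula,
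\begin{equation}\label{eq area}
dS_{M_\tau}\leq1_{\Gamma_\tau}\det X_{u_\tau}\,dS .
\end{equation}

We estimate the right side. Let $Y=w+sI$. On $\Gamma_\tau$, the vector $\tau D\psi$ is bounded by $C$, since $Du_\tau$, $Dh$, and $Df$ are. Hence $\tau\tr(YX_\psi)=\tau L\psi+\tau\nabla g\cdot D\psi=O(\eps)$ there. Also,
\[
\tr\big(Y(w-I)\big)=|w-I|^2+(1+s)(\tr w-q).
\]
Using \eqref{eq trace}, we obtain, on $\Gamma_\tau$,
\begin{equation}\label{eq contact}
0\leq\tr(YX_{u_\tau})=q+(q-1)s+2qs(1+s)-2q|w-I|^2+O(\eps).
\end{equation}
If $Y$ had an eigenvalue at most $\frac1{20}$, then $s\leq\frac1{20}$ and $|w-I|\geq\frac{19}{20}$, and the right side of \eqref{eq contact} would be negative. Therefore $Y\geq\frac1{20}I$ on $\Gamma_\tau$. The arithmetic-geometric mean inequality, \eqref{eq contact}, and \eqref{eq trace} now give
\[
\det X_{u_\tau}\leq\frac{\big(\tr(YX_{u_\tau})/q\big)^q}{\det Y}\leq J:=1+C(\eps+|w-I|)\qquad\text{on }\Gamma_\tau .
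\]
By \eqref{eq area}, the measure $\varrho_\tau=JS-S_{M_\tau}$ is nonnegative. By Lemma \ref{lemma w}, $\int(J-1)\,dS\leq C\sqrt\eps$. Consequently,
\begin{equation}\label{eq defect}
0\leq\tfrac12\varrho_\tau(\sn)\leq\int f\,d\varrho_\tau\leq n|W|-P(M_\tau)+C\sqrt\eps .
\end{equation}

Let $V(\tau)=|M_\tau|-|W|$. By the Wulff inequality, the right side of \eqref{eq defect} is at most $C|V(\tau)|+C\sqrt\eps$. Aleksandrov's formula and \eqref{eq mean} then yield
\[
|V'(\tau)|=\left|\int\psi J\,dS-\int\psi\,d\varrho_\tau\right|\leq C|V(\tau)|+C\sqrt\eps .
\]
Since $|u_0-f|\leq C\eps$, we have $|V(0)|\leq C\eps$. By Gr\"onwall's inequality, $|V(\tau)|\leq C\sqrt\eps$ for $|\tau|\leq\frac14$. Moreover, $P(M_\tau)\leq n|W|+C\sqrt\eps$ by \eqref{eq defect}. Theorem \ref{thm FMP} implies that $\alpha(M_\tau,W)\leq C\eps^{1/4}$.

For convex bodies with inradius at least $\frac18$ and diameter at most $C$, a small symmetric difference $\vartheta$ forces the Hausdorff distance to be at most $C\vartheta^{1/n}$. Hence there are $y_\pm\in\rn$ such that $u_{\pm1/4}\geq h_{M_{\pm1/4}}\geq f+\ell_{y_\pm}-C\eps^{1/(4n)}$, and so
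\[
\pm\tfrac14\psi\geq\ell_{y_\pm}-C\eps^{1/(4n)} .
\]
Adding the two inequalities shows that $|y_++y_-|\leq C\eps^{1/(4n)}$. Therefore $|\psi-4\ell_{y_+}|\leq C\eps^{1/(4n)}$.
\end{proof}

\begin{prop}\label{prop gap}
If $(W,g,K,\lambda)$ is $\eps$-admissible, then for every $\varphi\in C^\infty(\sn)$,
\[
Q(\varphi)\geq c\min_{z\in\rn}\|\varphi-\ell_z\|^2-C\left(\int\varphi\,dS\right)^2-C\eps\|\varphi\|^2 .
\]
\end{prop}

\begin{proof}
Let $\Lambda_1\leq\Lambda_2\leq\cdots$ be the eigenvalues of $-L$ on $L^2(S)$. Fix $\theta\in(0,\frac12)$, depending only on $n$, so that $|y|\geq\frac12$ and $|\psi-\ell_y|\leq\theta$ imply $\int\psi\ell_y\,dS\geq c$. Let $\eps_1=\eps(n,\theta)$ be given by Lemma \ref{lemma kernel}, and let $\eps\leq\eps_1$. We claim that $\Lambda_{n+2}>\eps_1$ when $\eps$ is small.

Suppose that $-L\psi=\Lambda\psi$, with $0<\Lambda\leq\eps_1$ and $\max|\psi|=1$. Lemma \ref{lemma kernel} gives $y$ with $|\psi-\ell_y|\leq\theta$, and then $\frac12\leq|y|\leq\frac32$. By \eqref{eq linear}, $\Lambda\int\psi\ell_y\,dS=\int g_y\psi\,dS$. Hence
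\begin{equation}\label{eq small}
\Lambda\leq C\sup|\nabla g| .
\end{equation}
For $r\in[0,1]$, the quadruple
\[
\big((1-r)K+rW,\ rg,\ K,\ (1-r)q+r\lambda\big)
\]
is $\eps$-admissible, and its operator is $L_r\psi=(1-r)\tr X_\psi+rL\psi$. These operators are elliptic and self-adjoint on the same space, so their eigenvalues depend continuously on $r$. At $r=0$, Hilbert's theorem gives $\Lambda_{n+2}>0$, and \eqref{eq small} improves this to $\Lambda_{n+2}>\eps_1$. If $C\eps<\eps_1$, then \eqref{eq small} shows that $\eps_1$ is not an eigenvalue for any $r$. The claim follows.

Now let $\|\phi\|=1$, and let $\phi$ be orthogonal to the constants and the linear functions. For $\chi=t\phi+bh+\ell_y$, we have $\int\chi\,dS=b\int h\,dS$. Thus $|b|\leq C\|\chi\|$, and by orthogonality $\|\chi\|^2\geq c(t^2+b^2+|y|^2)$. These functions $\chi$ form a space of dimension $n+2$, so some nonzero $\chi$ satisfies $Q(\chi)\geq\eps_1\|\chi\|^2$. On the other hand, Lemma \ref{lemma w} gives $-C\leq Q(h)\leq0$ and $|Q(\phi,h)|\leq C\sqrt\eps$. Together with \eqref{eq linear}, this yields
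\[
Q(\chi)\leq t^2Q(\phi)+C\sqrt\eps\,(t^2+b^2+|y|^2).
\]
It follows that $Q(\phi)\geq c$.

Finally, write a general $\varphi$ as $\phi+bh+\ell_z$, where $b=\int\varphi\,dS/\int h\,dS$ and $\phi$ is orthogonal to the constants and the linear functions. Then $|z|\leq C\|\varphi\|$, and the same estimates give $Q(\varphi)\geq c\|\phi\|^2-Cb^2-C\eps\|\varphi\|^2$. Since $\|\phi\|^2\geq\frac12\|\varphi-\ell_z\|^2-Cb^2$, the proof is complete.
\end{proof}

\subsection{Comparison of two convex bodies}
By \eqref{eq linear}, a translation interacts with other variations through the boundary values of $g_y$. The convexity of $g$ allows us to bound this interaction by the cost of the translation itself.

\begin{lemma}\label{lemma trace}
Let $(W,g,K,\lambda)$ be $\eps$-admissible, let $y\in\rn$, and let $a$ be the mean value of $g_y$ over $K$. Then
\[
\int(g_y-a)^2\,dS\leq C\eps\int_Kg_{yy}\,dx .
\]
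\end{lemma}

\begin{proof}
Let $b$ be a median of $g_y$ in $K$. Set $u=g_y-b$, $T=\int_K|u||\nabla u|$, and $G=\int_Kg_{yy}$. The $L^1$ Poincar\'e inequality on the convex body $K$, applied to $u|u|$, gives $\int_Ku^2\leq CT$. Since $h\geq\frac12$, we also have
\[
\int_{\partial K}u^2\leq2\int_K\Div(u^2x)\leq CT .
\]
Since $D^2g\geq0$, we have $|\nabla u|^2=|D^2g\,y|^2\leq g_{yy}\,\Delta g$. By the Cauchy-Schwarz inequality and an integration by parts,
\[
T^2\leq G\int_Ku^2\Delta g=G\left(\int_{\partial K}u^2\,\nabla g\cdot\nu-2\int_Ku\,\nabla u\cdot\nabla g\right)\leq C\eps GT .
\]
Hence $T\leq C\eps G$. As $(a-b)^2\leq C\int_Ku^2$, the lemma follows.
\end{proof}

\begin{prop}\label{prop two}
There exist $c_0,C_0>0$, depending only on $n$, with the following property. Let $(W,g,K_i,\lambda_i)$, $i=0,1$, be $\eps$-admissible, with $g\geq0$ on $\rn$ and $g\leq\eps$ on $K_0\cup K_1$. Write
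\[
v=|K_1|-|K_0|,\qquad R=d_H(K_0,K_1)\int(\lambda_0-g-H_{K_0})\,dS_{K_0}.
\]
Then
\[
\E(K_1)-\E(K_0)-\lambda_0v\geq c_0\,\alpha(K_0,K_1)^2-C_0\big(v^2+\eps(\lambda_1-\lambda_0)^2+R\big).
\]
\end{prop}

\begin{proof}
Let $K_t=(1-t)K_0+tK_1$ and $\lambda_t=(1-t)\lambda_0+t\lambda_1$. We have $0\leq g\leq\eps$ on $K_t$. By \eqref{eq convex}, the quadruple $(W,g,K_t,\lambda_t)$ is $3\eps$-admissible. The objects attached to it carry the subscript $t$. Let $\psi=h_{K_1}-h_{K_0}$, let $\ell_y$ be its orthogonal projection onto the linear functions in $L^2(S_{1/2})$, and set
\[
\varphi=\psi-\ell_y,\qquad\beta=\|\varphi\|_{1/2}.
\]
Then $|y|\leq Cd_H(K_0,K_1)$. Also $\beta\leq C\eps$, since $\psi$ is within $2\eps$ of a linear function. We have $A_{K_t}\leq2A_{K_{1/2}}$ for all $t$, and $A_{K_t}\geq\frac12A_{K_{1/2}}$ for $t\in[\frac14,\frac34]$. Therefore
\begin{equation}\label{eq norms}
\|\varphi\|_t\leq C\beta\ \text{ for }t\in[0,1],\qquad\min_z\|\varphi-\ell_z\|_t\geq c\beta\ \text{ for }t\in[\tfrac14,\tfrac34].
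\end{equation}
The map $(t,\nu)\mapsto D(h_{K_0}+t\varphi)(\nu)$ has Jacobian $|\varphi|\det A_{K_t}$, and its image contains $K_0\triangle(K_1-y)$. Hence
\begin{equation}\label{eq alpha}
\alpha(K_0,K_1)\leq C\beta .
\end{equation}

Let $V(t)=|K_t|$, so that $V'(t)=\int\varphi\,dS_t$. By Lemma \ref{lemma w} and \eqref{eq norms},
\[
\left|V'(t)-\int\varphi\,dS_W\right|=\left|\int\varphi(1-\det w_t)\,dS_t\right|\leq C\sqrt\eps\,\beta .
\]
Since $\int_0^1V'\,dt=v$, we obtain
\begin{equation}\label{eq volume}
|V'(t)-v|\leq C\sqrt\eps\,\beta,\qquad|V'(t)|\leq C\beta\leq C\eps .
\end{equation}

Let $G_t=\int_{K_t}g_{yy}$, let $a_t$ be the mean value of $g_y$ over $K_t$, and let $b_t=\int(g_y-a_t)\varphi\,dS_t$. By Lemma \ref{lemma trace} and \eqref{eq norms},
\begin{equation}\label{eq cross}
|b_t|\leq\tfrac14G_t+C\eps\beta^2 .
\end{equation}
Differentiating $V(t)a_t=\int_{K_t}g_y$ gives $V(t)a_t'=G_t+b_t$. The translation invariance of $P$ gives $\int H_{K_0}\ell_y\,dS_0=0$, so that $V(0)a_0=\int g\,\ell_y\,dS_0=-\int s_0\ell_y\,dS_0$. Therefore
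\begin{equation}\label{eq a}
|a_t|\leq CR+C\beta^2+C\int_0^tG_r\,dr .
\end{equation}
By \eqref{eq linear}, $Q_t(\psi)=Q_t(\varphi)+2b_t+2a_tV'(t)+G_t$. Proposition \ref{prop gap}, \eqref{eq norms}, \eqref{eq volume}, and \eqref{eq cross} now give
\[
Q_t(\psi)\geq c\beta^2\,1_{[\frac14,\frac34]}(t)-Cv^2-C\eps\beta^2+\tfrac12G_t-C\eps|a_t| .
\]
Multiply by $1-t$, integrate, and use \eqref{eq a}. Since $\int_0^1(1-t)\int_0^tG_r\,dr\,dt\leq\int_0^1(1-t)G_t\,dt$, the terms containing $G$ have a nonnegative sum when $\eps$ is small. Thus
\begin{equation}\label{eq integrated}
\int_0^1(1-t)Q_t(\psi)\,dt\geq c\beta^2-Cv^2-CR .
\end{equation}

It remains to expand the energy. The function
\[
\Theta(t)=\frac{d}{dt}\E(K_t)-\lambda_tV'(t)=-\int s_t\psi\,dS_t
\]
satisfies $\Theta(0)\geq-R$ and $\Theta'=Q_t(\psi)-(\lambda_1-\lambda_0)V'$. From $\int_0^1\Theta=\Theta(0)+\int_0^1(1-t)\Theta'$, we get
\[
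\E(K_1)-\E(K_0)-\lambda_0v=\Theta(0)+\int_0^1(1-t)Q_t(\psi)\,dt+(\lambda_1-\lambda_0)\int_0^1(2t-1)\big(V'(t)-v\big)\,dt .
\]
By \eqref{eq volume}, the last term is at least $-C\sqrt\eps\,|\lambda_1-\lambda_0|\,\beta$. The result follows from \eqref{eq integrated}, Young's inequality, and \eqref{eq alpha}.
\end{proof}

\section{The convex hull of a perturbed minimizer}\label{section hull}

In this section, $\eta>0$ is a sufficiently small constant depending only on $n$. The constants $c$ and $C$ do not depend on $\eta$. We assume that
\begin{equation}\label{eq standing}
\begin{gathered}
W\text{ is of class }C^\infty_+,\qquad B\subset W\subset(n+1)B,\\
g\text{ is smooth, convex, and coercive},\qquad\min g=0,\qquad|\nabla g|\leq\eta^3 .
\end{gathered}
\end{equation}
Let $m=|W|$ and $N=C_0+1+|B|^{-1}$, with $C_0$ as in Proposition \ref{prop two}. For $|\mu-q|\leq\eta$, we replace the volume constraint by a penalty and define
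\[
\F_\mu(E)=\E(E)-\mu|E|+N(|E|-m)^2 .
\]
We will use the elementary inequalities
\begin{equation}\label{eq elementary}
m-\frac{(v-m)^2}{m}\leq nm^{\frac1n}v^{\frac{n-1}{n}}-qv\leq m\qquad(v\geq0).
\end{equation}
The first follows from $t^{-1/n}\geq1-(t-1)/n$, and the second from the arithmetic-geometric mean inequality.

Let $0\leq\delta\leq\eta$ and let $\gamma\in C^\infty(\rn)$ satisfy $|\gamma|\leq\delta$. Nothing is assumed about the derivatives of $\gamma$. For the rest of the section, $E$ is a minimizer of
\begin{equation}\label{eq perturbed}
\F_\mu(E)+\int_E\gamma\,dx
\end{equation}
among all sets of finite volume and finite perimeter. It exists by the direct method, because $g$ is coercive. We write
\[
\lambda=\mu-2N(|E|-m).
\]
The first lemma is a variant of \cite[Theorem 5]{FM}.

\begin{lemma}\label{lemma close}
We have $|\lambda-q|\leq C\sqrt\eta$ and $P(E)\leq nm+C\sqrt\eta$. The set $E$ has a compact representative whose boundary is the support of its perimeter measure. For a suitable choice of the origin, $g\leq C\eta$ on $3W$ and
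\[
\big(1-C\eta^{\frac1{2n}}\big)W\subset E\subset\big(1+C\eta^{\frac1{2n}}\big)W .
\]
\end{lemma}

\begin{proof}
On a translate of $W$ containing a zero of $g$, the functional \eqref{eq perturbed} is at most $m+C\eta$. By \eqref{eq elementary} and the choice of $N$,
\[
\Big(P(E)-nm^{\frac1n}|E|^{\frac{n-1}{n}}\Big)+(|E|-m)^2+\int_Eg\leq C\eta+2\eta|E| .
\]
All three terms on the left are nonnegative, so each is at most $C\eta$. This gives the bounds on $\lambda$ and $P(E)$. By Theorem \ref{thm FMP}, we may choose the origin so that $|E\triangle W|\leq C\sqrt\eta$. Then $g\leq C\eta$ at some point of $W$, and hence on $3W$.

By minimality, $P(E)\leq P(F)+C|E\triangle F|$ whenever $F\subset E\cup3W$. We test this by removing a small ball, and by adding a small ball centered in $2W$. As $1\leq f\leq n+1$, the usual argument \cite[Chapter 21]{Maggi} gives the following for $r\leq c$ and $x$ in the support of the perimeter measure: $|E\cap(x+rB)|\geq cr^n$, and $|(x+rB)\setminus E|\geq cr^n$ if $x\in2W$. Comparing with $|E\triangle W|\leq C\sqrt\eta$, we see that the support lies within $C\eta^{1/(2n)}$ of $\partial W$. By the density estimates, it has measure zero. The remaining assertions follow.
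\end{proof}

We use this representative and this origin. By Lemma \ref{lemma regular} and elliptic regularity, $\partial E$ is smooth near each point at which it is touched by a ball from either side. At such a point, with $\II$ the second fundamental form,
\begin{equation}\label{eq EL}
H_E+g+\gamma=\lambda,\qquad\text{where }H_E=\tr\big(A_f(\nu_E)\,\II\big).
\end{equation}
Write $\widehat E=\conv E$.

\begin{lemma}\label{lemma smooth}
For every $\xi>0$, there is a body $K$ of class $C^\infty_+$ such that
\[
\widehat E\subset K\subset\widehat E+\xi B,\qquad H_K+g(Dh_K)\leq\lambda+\delta+\xi .
\]
\end{lemma}

\begin{proof}
Let $h=h_{\widehat E}$, and let $\nu$ be a point at which $h$ is twice differentiable. Then $x=Dh(\nu)$ belongs to $E$, and $\partial E$ is smooth near $x$. For $z\in\nu^\perp$, the set $E$ contains points $x+tz-\frac{t^2}{2}\II(z,z)\nu+o(t^2)$. Pairing them with $\nu+tp$, where $p\in\nu^\perp$, we find
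\[
A_h(p,p)\geq2p\cdot z-\II(z,z).
\]
Taking $z$ to be a small multiple of $p$ shows that $A_h>0$. Taking $p=A_h^{-1}z$ shows that $A_h^{-1}\leq\II$. By \eqref{eq EL},
\[
\tr(A_fA_h^{-1})+g(Dh)\leq\lambda+\delta\qquad\text{almost everywhere on }\sn .
\]
Let $h_j(\nu)=\int h(O\nu)\chi_j(O)\,dO$, where the $\chi_j$ are smooth probability densities on $SO(n)$ whose supports shrink to the identity. These are smooth support functions converging uniformly to $h$. The singular part of the Hessian of $h$ is nonnegative, and so
\[
A_{h_j}(\nu)\geq\int O^TA_h(O\nu)O\,\chi_j(O)\,dO,\qquad Dh_j(\nu)=\int O^TDh(O\nu)\,\chi_j(O)\,dO .
\]
Since $A_f$ is continuous and positive definite, Jensen's inequality gives $\tr(A_fA_{h_j}^{-1})+g(Dh_j)\leq\lambda+\delta+o(1)$, uniformly on $\sn$. Take $h_K=h_j+\xi/2$ with $j$ large.
\end{proof}

The next lemma provides a barrier whose mean curvature drops by a definite amount on a prescribed small set of normals.

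\begin{lemma}\label{lemma barrier}
There exists $\kappa>0$, depending only on $n$, with the following property. If $U\subset\sn$ is compact and $S_W(U)\leq\kappa$, then there is a body $M$ of class $C^\infty_+$ such that
\[
0\in M\subset(1-\kappa)W,\qquad H_M\leq n\ \text{ on }\sn,\qquad H_M\leq q-\tfrac14\ \text{ on }U .
\]
\end{lemma}

\begin{proof}
Let $b>0$ be a constant to be fixed, and let $\kappa\leq b^q$. Choose a smooth $\chi\geq0$ with $\chi\geq\det A_f$ on $U$ and $\int\chi\,d\sigma\leq2\kappa$. Let $Z$ be the origin-symmetric solution of the Minkowski problem
\[
\det A_Z(\nu)=1+b^{-q}\big(\chi(\nu)+\chi(-\nu)\big).
\]
Its surface area is at most $\sigma(\sn)+4$. By the isoperimetric inequality, $\int h_Z\,d\sigma\leq\int h_Z\,dS_Z=n|Z|\leq C$. Hence $Z\subset\rho B\subset\rho W$, where $\rho$ depends only on $n$ and not on $b$.

Fix $b=1/(8q\rho)$ and $\kappa=\min\{b^q,b\rho/2\}$, and set
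\[
M=\frac{W+bZ}{1+2b\rho}.
\]
Then $0\in M\subset(1-\kappa)W$. With $T=bA_f^{-1/2}A_ZA_f^{-1/2}$, we have $H_M=(1+\frac1{4q})\tr\big((I+T)^{-1}\big)\leq n$. On $U$ we have $\det T\geq1$, so $T$ has an eigenvalue at least $1$, and $\tr\big((I+T)^{-1}\big)\leq q-\frac12$.
\end{proof}

\begin{prop}\label{prop hull}
Let $\delta>0$, and let $K$ be given by Lemma \ref{lemma smooth} with $\xi=\delta^2$. Then
\[
(1-24\delta)K\subset E\subset K,\qquad\F_\mu(K)\leq\F_\mu(E)+C\delta^2 .
\]
\end{prop}

\begin{proof}
Consider the compact set of pairs $(x,\nu)\in\partial E\times\sn$ such that
\begin{equation}\label{eq pairs}
x+\tfrac1n\big(W-Df(\nu)\big)\subset E,\qquad x\cdot\nu\leq h_{\widehat E}(\nu)-\delta^2 .
\end{equation}
Let $\Sigma\subset\partial E$ and $U\subset\sn$ be its two projections. We first show that $S_W(U)\leq\kappa$.

For each such pair, $\partial E$ is smooth near $x$, its normal at $x$ is $\nu$, and the eigenvalues of $A_f\II$ are at most $n$. Their sum is positive by \eqref{eq EL}, so they are bounded in absolute value by $C$. By the area formula, $S_W(U)\leq C\Hn(\Sigma)$. The set $\Gamma=\partial E\cap\partial\widehat E$ also consists of smooth points, and it is disjoint from $\Sigma$. On $\Gamma$ we have $\II\geq0$, and the normals cover $\sn$. By the arithmetic-geometric mean inequality and \eqref{eq EL},
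\[
nm=\int f\,dS_W\leq\int_\Gamma f(\nu_E)\det(A_f\II)\,d\Hn\leq(1+C\sqrt\eta)\int_\Gamma f(\nu_E)\,d\Hn .
\]
Since $P(E)\leq nm+C\sqrt\eta$, we get $\Hn(\Sigma)\leq C\sqrt\eta$. Hence $S_W(U)\leq\kappa$ when $\eta$ is small.

Let $M$ be given by Lemma \ref{lemma barrier}, and let $M_t=(1-t)K+tM$. Since $H_K\leq\lambda+2\delta\leq n$, we have $H_{M_t}\leq n$ by \eqref{eq convex}. Thus $A_{M_t}\geq\frac1nA_f$, that is, $\frac1nW$ is a Minkowski summand of $M_t$. By Lemma \ref{lemma close}, $M_1$ lies in the interior of $E$, and $h_K-h_M\geq\kappa/2$.

Let $t$ be the smallest number in $[0,1]$ such that $M_{t'}\subset E$ for all $t'\in[t,1]$, and suppose that $t>24\delta$. Then $M_t$ touches $\partial E$ at some point $x=Dh_{M_t}(\nu)$. The first condition in \eqref{eq pairs} holds because $\frac1nW$ is a summand of $M_t$. The second holds because
\[
x\cdot\nu\leq h_K(\nu)-\tfrac12t\kappa\leq h_{\widehat E}(\nu)+\delta^2-12\kappa\delta
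\]
and $\delta\leq\eta\leq\kappa$. Hence $\nu\in U$. Comparing curvatures at $x$ and using \eqref{eq EL} and \eqref{eq convex}, we find
\[
\lambda-\delta\leq H_{M_t}(\nu)+g(x)\leq(1-t)(\lambda+2\delta)+t\big(q-\tfrac14+C\eta\big)\leq\lambda+2\delta-\frac t8 .
\]
This contradicts $t>24\delta$. Therefore $(1-24\delta)K\subset M_{24\delta}\subset E$.

It remains to compare the energies. For $0\leq r\leq\frac1{2n}$, the function $h_K-rf$ is the support function of a body $K^r$ of class $C^\infty_+$. The boundaries of these bodies foliate a layer inside $\partial K$. On this layer, define a vector field by
\[
\zeta\big(Dh_K(\nu)-rDf(\nu)\big)=Df(\nu).
\]
It is constant along the segments on which $\nu$ is fixed. If $w_1,\dots,w_q$ are the eigenvalues of the matrix $w$ of $K$, it follows that
\[
\Div\zeta=H_{K^r}(\nu)=\sum_{i=1}^q\frac{w_i}{1-rw_i}\leq H_K(\nu)+Cr .
\]
Cutting off where $r\geq\frac1{4n}$, we obtain a smooth field on $K$ with values in $W$. Since $h_K\leq2f$, we have $K^{48\delta}\subset(1-24\delta)K\subset E$. Hence $\Div\zeta+g\leq\lambda+C\delta$ on $K\setminus E$. By the divergence theorem, $P(K)=\int_K\Div\zeta$ and $P(E)\geq\int_E\Div\zeta$. Therefore
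\[
\E(K)-\E(E)\leq(\lambda+C\delta)|K\setminus E| .
\]
The other terms of $\F_\mu(K)-\F_\mu(E)$ add up to $-\lambda|K\setminus E|+N|K\setminus E|^2$. As $|K\setminus E|\leq C\delta$, the proof is complete.
\end{proof}

\section{Uniqueness and stability for small mass}\label{section proof}

\subsection{Smooth data}
We keep the assumptions \eqref{eq standing}. For each $\mu$ with $|\mu-q|\leq\eta$, choose a minimizer $E_\mu$ of $\F_\mu$. It is a convex body, since Proposition \ref{prop hull} applies with $\gamma=0$ and every $\delta\in(0,\eta]$.

\begin{prop}\label{prop penalized}
If $0<\delta\leq\eta$ and $\F_\mu(F)\leq\F_\mu(E_\mu)+\delta^2$, then $\alpha(F,E_\mu)\leq C\delta$.
\end{prop}

\begin{proof}
Choose a smooth $\chi:\rn\to[0,1]$ with $\int|\chi-1_F|\leq\delta$. Let $\gamma=\delta(1-2\chi)$, and let $E$ minimize \eqref{eq perturbed}. For every set $G$ of finite volume, $\int_G\gamma$ differs from $\delta(|G\triangle F|-|F|)$ by at most $2\delta^2$. Comparing $E$ with $F$, we get
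\begin{equation}\label{eq selection}
\F_\mu(E)+\delta|E\triangle F|\leq\F_\mu(E_\mu)+5\delta^2 .
\end{equation}
In particular, $|E\triangle F|\leq5\delta$. Let $K_1$ be the body associated with $E$ in Proposition \ref{prop hull}. Then
\begin{equation}\label{eq K1}
|K_1\triangle E|+|K_1\triangle F|\leq C\delta,\qquad\F_\mu(K_1)\leq\F_\mu(E_\mu)+C\delta^2 .
\end{equation}
Set
\[
\lambda_0=\mu-2N(|E_\mu|-m),\qquad\lambda_1=\mu-2N(|E|-m)+2\delta,\qquad v=|K_1|-|E_\mu| ,
\]
so that $\lambda_1-\lambda_0=-2Nv+O(\delta)$.

Next, apply Lemma \ref{lemma smooth} to $E_\mu$, with no perturbation and with $\xi=1/j$. This gives bodies $K_{0,j}\to E_\mu$. By Lemma \ref{lemma close}, for large $j$ the quadruples $(W,g,K_{0,j},\lambda_0+1/j)$ and $(W,g,K_1,\lambda_1)$ satisfy the assumptions of Proposition \ref{prop two} with $\eps=C\eta^{1/(2n)}$. We claim that the error term $R$ tends to $0$. Indeed, let $s_j=\lambda_0+1/j-g-H_{K_{0,j}}\geq0$, and choose the origin as in Lemma \ref{lemma close} for $E_\mu$, so that $h_{K_{0,j}}\geq\frac12$. The first variation formula, applied to dilations, gives
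\[
\int s_jh_{K_{0,j}}\,dS_{K_{0,j}}=n\big(\lambda_0+\tfrac1j\big)|K_{0,j}|-qP(K_{0,j})-\int_{K_{0,j}}(ng+x\cdot\nabla g)\,dx .
\]
The right side tends to $-\frac{d}{dr}\big|_{r=1}\F_\mu(rE_\mu)=0$, and the claim follows.

Letting $j\to\infty$ in Proposition \ref{prop two}, we obtain
\begin{align*}
\F_\mu(K_1)-\F_\mu(E_\mu)&=\E(K_1)-\E(E_\mu)-\lambda_0v+Nv^2\\
&\geq c_0\,\alpha(E_\mu,K_1)^2+(N-C_0-8C_0N^2\eps)v^2-C\delta^2 .
\end{align*}
The coefficient of $v^2$ is positive when $\eta$ is small. By \eqref{eq K1}, we conclude that $\alpha(E_\mu,K_1)\leq C\delta$, and then that $\alpha(F,E_\mu)\leq C\delta$.
\end{proof}

\begin{lemma}\label{lemma mu}
There exists $\mu\in[q-\eta,q+\eta]$ such that $|E_\mu|=m$.
\end{lemma}

\begin{proof}
The volumes $|E_\mu|$ are bounded, so $\F_\mu(E_{\mu'})\leq\F_\mu(E_\mu)+C|\mu-\mu'|$. By Proposition \ref{prop penalized}, the function $\mu\mapsto|E_\mu|$ is continuous.

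Let $\mu=q\pm\eta$. By the Wulff inequality and \eqref{eq elementary}, $\F_\mu(E_\mu)\geq m\mp\eta|E_\mu|$. On the other hand, testing with a homothetic copy of $W$ that has volume $m\pm\frac{\eta}{2N}$ and contains a zero of $g$, we get
\[
\F_\mu(E_\mu)\leq m\mp\eta m-\frac{\eta^2}{4N}+C\eta^3<m\mp\eta m .
\]
Hence $|E_{q-\eta}|<m<|E_{q+\eta}|$, and the lemma follows.
\end{proof}

\subsection{General data}
We now fix $\eta$ and set $\eps_n=\eta^3$.

\begin{proof}[Proof of Theorem \ref{thm uniform}]
Assume first that \eqref{eq standing} holds. Let $K=E_\mu$, with $\mu$ as in Lemma \ref{lemma mu}. By Lemma \ref{lemma close}, $K$ lies in a translate of $2W$ on which $g\leq1$. If $|F|=m$, then $\E(F)-\E(K)=\F_\mu(F)-\F_\mu(K)\geq0$. When this difference is at most $\eta^2$, the desired inequality follows from Proposition \ref{prop penalized}. Otherwise it follows from $\alpha(F,K)\leq2m\leq C$. The resulting constant depends only on $n$.

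In general, choose bodies $W_j\to W$ of class $C^\infty_+$ with $B\subset W_j\subset(n+1)B$, and mollifications $g_j$ of $g$. The $g_j$ are convex and $\eps_n$-Lipschitz, and they converge to $g$ uniformly. Adding a constant to the potential does not affect the statement, so the first case gives bodies $K_j$ for the data $(W_j,g_j)$. These stay in a bounded set, as $g$ is coercive. A subsequence converges to a convex body $K$ of volume $|W|$, contained in a translate of $2W$.

Let $|F|=|W|$ and $\E(F)<\infty$. A convex coercive function grows at least linearly, so $\int_F|x|\,dx<\infty$. Choose $r_j\to1$ with $|r_jF|=|W_j|$. The energies of $r_jF$ and $K_j$ for the data $(W_j,g_j)$ converge to $\E(F)$ and $\E(K)$, and $\alpha(r_jF,K_j)\to\alpha(F,K)$. The inequality therefore passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
We may assume that $\min g=0$. Suppose first that $g$ is $\Lambda$-Lipschitz. By John's theorem, there are $T\in GL(n)$ and $z\in\rn$ such that $W'=T(W-z)$ satisfies $B\subset W'\subset nB$. Translating the Wulff shape does not change $P$. Applying $T$ to both the Wulff shape and the set multiplies $P$ by $|\det T|$. Let $r=(m/|W|)^{1/n}$, and let $\E'$ be the free energy for the Wulff shape $W'$ and the potential $x\mapsto rg(rT^{-1}x)$. If $|F|=m$, then
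\[
|r^{-1}TF|=|W'|,\qquad\E'(r^{-1}TF)=|\det T|\,r^{1-n}\,\E(F).
\]
The new potential has Lipschitz constant at most $r^2\|T^{-1}\|\Lambda$, which is less than $\eps_n$ for small $m$. Let $K$ be given by Theorem \ref{thm uniform}, and let $K_m=rT^{-1}K$. Then
\[
\E(F)-\E(K_m)\geq c_n'\,|W'|\,|W|\,r^{n-1}\left(\frac{\alpha(F,K_m)}{m}\right)^2,
\]
which gives \eqref{eq main} with $c_n=c_n'|B|$. By the Wulff inequality, $\int_{K_m}g$ is at most the integral of $g$ over a translate of $rW$ containing a zero of $g$. Since $K_m$ lies in a translate of $2rW$, it follows that $\max_{K_m}g\to0$ as $m\to0$.

For a general $g$, let $\widetilde g(x)=\inf_y\{g(y)+\Lambda|x-y|\}$. This function is convex, coercive, and Lipschitz, and $0\leq\widetilde g\leq g$. For large $\Lambda$, we have $\widetilde g=g$ on $\{g\leq1\}$, and then $\widetilde g>1$ elsewhere by convexity. For small $m$, the body $K_m$ constructed for $\widetilde g$ therefore lies in $\{g\leq1\}$. Replacing $\widetilde g$ by $g$ leaves the energy of $K_m$ unchanged and does not decrease that of $F$. This proves \eqref{eq main}.

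Finally, if $F$ is a minimizer, then $\alpha(F,K_m)=0$. The infimum defining $\alpha$ is attained, so $F$ is a translate of $K_m$.
\end{proof}

\subsection{A smooth potential for which uniqueness fails}
The convexity of $g$ cannot be dropped from Theorem \ref{thm main}, even for the Euclidean perimeter.

\begin{prop}\label{prop example}
Let $W=B$ and $g(x)=(|x|^2-1)^2$. For every sufficiently small $m$, there are two minimizers of mass $m$ that are not translates of each other.
\end{prop}

\begin{proof}
A minimizer $E$ exists because $g$ is coercive, and its rotations about the origin are minimizers as well. Suppose that all of them are translates of $E$. Then $E$ is rotationally symmetric about its centroid. Since its perimeter is finite, its reduced boundary has an outermost sphere, which is isolated. By the Euler-Lagrange equation, $g$ is constant on this sphere, so the sphere is centered at the origin. When $m$ is small, so is $P(E)\leq\E(E)$, and hence so is the radius of the sphere. Thus $g\geq\frac12$ on $E$. By the isoperimetric inequality, a ball of volume $m$ centered at a point of $\sn$ then has less energy than $E$, which is a contradiction.
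\end{proof}

\end{document}
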